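\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{\bf Conjecture}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\SU}{\mathrm{SU}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}^2}
\newcommand{\hX}{\widehat{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ch}{\operatorname{ch}}
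\newcommand{\JK}{\operatorname{JK}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[$\mathrm{SU}(N)$-Donaldson invariants of the projective plane]
{$\mathrm{SU}(N)$-Donaldson invariants of the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moore and Witten conjectured that the rank two Donaldson invariants of
$\mathbb{C}\mathrm{P}^2$ are generated by a regularized integral over the
$u$-plane. This was proved by Malmendier and Ono and by Griffin, Malmendier and
Ono. In 1998 Mari\~no and Moore extended the prediction to the gauge group
$\mathrm{SU}(N)$, where the $u$-plane becomes a Coulomb branch of dimension
$N-1$. We prove this prediction for every $N$, for $\mathbb{C}\mathrm{P}^2$ and
for its blow-up at a point, whenever the degree is prime to the rank.
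\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

The Donaldson invariants of a four-manifold are intersection numbers on moduli
spaces of instantons. They were first defined for bundles of rank two, and
Kronheimer \cite{Kr} extended the definition to every rank $N$. On a projective
surface, their algebraic counterparts are integrals over moduli spaces of stable
sheaves.

For the projective plane $\CP$, the rank two invariants are given by modular
formulas of G\"ottsche \cite{Go} (see also \cite{GZ}), which were proved
unconditionally by G\"ottsche, Nakajima and Yoshioka \cite{GNY}. In higher rank
there are the wall-crossing formulas of Mochizuki \cite{Mo}, and the recent
preprint \cite{BBST} gives a residue algorithm and uses it to compute expansions
in rank three. These results do not identify the generating function.

Theoretical physics predicts what it should be. Moore and Witten \cite{MW}
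expressed the rank two invariants of a manifold with $b_2^+=1$ as an integral
over the $u$-plane, plus terms involving Seiberg-Witten invariants. Mari\~no and
Moore \cite{MM} did the same for the gauge group $\SU(N)$; see also \cite{LNS}.
Their integral is taken over the \emph{Coulomb branch}, the base of a family of
hyperelliptic curves of genus $N-1$. The integrand is singular along the
discriminant and grows at infinity, so its convergence is part of the problem.
For $\CP$ the Seiberg-Witten terms vanish, and \cite[(1.4)]{MM} becomes the
following statement.

\begin{conjecture}[Moore and Witten \cite{MW}, Mari\~no and Moore \cite{MM}]
For every $N\ge2$, the regularized $\SU(N)$ Coulomb branch integral of $\CP$
generates its rank $N$ Donaldson invariants.
\end{conjecture}

For $N=2$ this was proved by Malmendier and Ono \cite{MO} for odd first Chern
class, and by Griffin, Malmendier and Ono \cite{GMO} for even first Chern class.
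Both proofs integrate by parts on a modular curve using a mock modular form. For
$N\ge3$ the Coulomb branch is not a modular curve. Furrer and Singh \cite{FS}
list the evaluation of the integral for $\CP$ as a problem for future work, and
Furrer and Khlaif \cite{FK} describe the evaluation of higher rank integrals as
out of reach.

We prove the following theorem. The generating function $Z_{\mathrm{DW}}$ and the
integral $Z_{\mathrm u}$ are defined in (\ref{ZDW}) and (\ref{Zu}).

\begin{theorem}\label{MainTheorem}
Let $N\ge2$, and let $X$ be $\CP$ or its blow-up at a point. Let
$J\in H^2(X,\Z)$ be ample, and suppose that $c_1\in H^2(X,\Z)$ satisfies
$\gcd(N,c_1\cdot J)=1$. Then the Coulomb branch integrand is locally integrable
along the whole discriminant, the regularized integral converges, and
\[
Z_{\mathrm u}=Z_{\mathrm{DW}}.
\]
\end{theorem}

\noindent
{\it Two remarks.}

\noindent 1) The identity includes the point and surface observables of all $N-1$
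Casimirs, and there is no undetermined constant. Throughout, Donaldson invariants
are the algebraic ones. We do not compare them with Kronheimer's gauge-theoretic
definition.

\noindent 2) When the degree is not prime to $N$, the invariants are defined by
passing to the blow-up and adding the exceptional class to $c_1$, as in
\cite{Kr}. Theorem~\ref{MainTheorem} applies there. In particular, it expresses
the invariants of $\CP$ with $c_1=0$ by integrals for the blow-up. We do not
treat the integral for $\CP$ itself in that case.

\medskip
The proof does not evaluate either side in closed form. We define versions of
both sides for every Levi subgroup of $\SU(N)$. We show that both satisfy the
same wall-crossing, vanishing and blow-up formulas, and that these formulas have
only one solution. Using vanishing and blow-up formulas in this way goes back to
G\"ottsche \cite{Go}, and the link with instanton counting follows \cite{GNY}.
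Jeffrey-Kirwan residues on spaces of Klyachko filtrations, which we use on the
algebraic side, also underlie \cite{BBST}; see \cite{BBRT} for rank two.

Section~\ref{Section2} fixes notation. In Section~\ref{Section3} we recall the
work of Nakajima and Yoshioka, define the integral, and prove the uniqueness
statement (Theorem~\ref{Criterion}). In Section~\ref{Section4} we verify its
hypotheses and deduce Theorem~\ref{MainTheorem}.

\section{Some relevant classical functions}\label{Section2}

Let $V=\{\nu\in\R^N:\sum\nu_i=0\}$. Let $Q_j\subset V$ be the orthogonal
projection of the set of integer vectors with sum $j$, and put $Q=Q_0$. The
positive roots are $\alpha(\nu)=\nu_i-\nu_k$ for $i<k$, and $\rho$ is half their
sum. For $I\subset\{1,\dots,N\}$ put $\omega_I(\nu)=\sum_{i\in I}\nu_i$.

For $b\in V_\C$ and $\Lambda\ne0$, the \emph{Seiberg-Witten curve} is
\begin{equation}
\Sigma:\quad w+\frac{\Lambda^{2N}}{w}=P(x):=\prod_{i=1}^N(x-b_i).
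\end{equation}
It is smooth of genus $N-1$ unless
$\Delta:=\operatorname{disc}(P-2\Lambda^N)\operatorname{disc}(P+2\Lambda^N)$
vanishes. The Coulomb branch $V_\C/S_N$ has coordinates
$u_k=\frac1k\sum_ib_i^k$ for $2\le k\le N$.

Suppose that $|b_i-b_k|>4|\Lambda|$ whenever $i\in I$ and $k\notin I$. Then there
is a cycle $A_I$ surrounding the $b_i$ with $i\in I$, on the sheet
$|w|>|\Lambda|^N$. In this case we say that $A_I$ is \emph{available}. In the
\emph{weak coupling region}, where $|\Lambda|$ is much smaller than all
$|b_i-b_k|$, we have coordinates
\[
a_i=\frac1{2\pi i}\oint_{A_{\{i\}}}x\,\frac{dw}{w}=b_i+O(\Lambda^{2N}).
\]
We identify the span of the $A$-cycles with $V^*$ by $A_I=\omega_I$. For suitable
$B$-cycles the period matrix, viewed as a bilinear form on $V$, is
\begin{equation}\label{tau}
\tau=\frac{i}{\pi}\sum_{\alpha>0}\log\Big(\frac{\alpha(a)}{\Lambda}\Big)\,
\alpha\otimes\alpha+\tau^{\mathrm{inst}},\qquad
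\tau^{\mathrm{inst}}=O(\Lambda^{2N}).
\end{equation}
See \cite[\S2]{NY2}, whose variable $a$ is $-i$ times ours. We put $Y=\im\tau$.
For $v\in V_\C^*$ let
\begin{equation}
\theta_j(v)=\sum_{m\in Q_j}\exp\big(\pi i\,\tau(m,m)-\pi i\,\rho(m)-v(m)\big),
\qquad \theta=\theta_0 .
\end{equation}
For $s=(s_2,\dots,s_N)$ put $v(s)=\sum_ks_k\,\partial u_k/\partial a\in V_\C^*$.
The \emph{contact term} $T(s)$ is the quadratic part of $\log\theta(v(s))$.
Finally, let $\fD=\det(\partial u/\partial a)$, normalized so that
$\fD=\prod_{\alpha>0}\alpha(a)+O(\Lambda^{2N})$. Thomae's formula gives
\begin{equation}\label{Thomae}
\theta(0)^8=\Delta/\fD^4 .
\end{equation}
In estimates, $c$ and $C$ denote positive constants.

\section{$\SU(N)$-Donaldson invariants on $\CP$}\label{Section3}

Let $\hX$ be the blow-up of $\CP$ at the origin $0\in\C^2$. Let $H$ be the class
of a line, $E$ the exceptional class, and $F=H-E$ the fiber class. The ample
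classes on $\hX$ are the positive multiples of $J_t=H+tF$ with $t>0$. We also
allow $t=0$. When $X=\CP$, we take $t=0$ and omit every term involving $E$. The
canonical class of $X$ is $K$, and its signature is $\sigma\in\{0,1\}$.

Under the hypotheses of Theorem~\ref{MainTheorem}, let $\mathfrak M(c_2)$ be the
moduli space of $J$-stable torsion-free sheaves of rank $N$ with Chern classes
$c_1,c_2$. It is smooth and projective of dimension $d-N^2+1$, where
$d=2Nc_2-(N-1)c_1^2$ is the discriminant. For a universal sheaf $\cE$ and a
homology class $S$, put
\[
\mu_k(S)=(k-1)!\,\big[\ch(\cE)\,e^{-c_1(\cE)/N}\big]_k\big/S .
\]
For $N=2$, the class $-\mu_2$ is Donaldson's. The generating function is
\begin{equation}\label{ZDW}
Z_{\mathrm{DW}}=\sum_{c_2}(i\Lambda)^{d}\int_{\mathfrak M(c_2)}
\exp\sum_{k=2}^N\big(p_k\mu_k(\pt)+s_k\mu_k(H)+s_k'\mu_k(E)\big).
\end{equation}

A \emph{flux} for $c_1=jH+j'E$ is a vector $\lambda=hH+mE$ with $h\in Q_j$ and
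$m\in Q_{j'}$. A sum of $N$ line bundles has a flux, namely the projection of its
vector of first Chern classes. Put $\mathbf v=v(s)H+v(s')E$ and
\begin{equation}\label{Zlambda}
\begin{split}
Z_\lambda=(-1)^{\binom N2}\,\fD^2\,\theta(0)^{\sigma}\,
\exp\Big(&-\pi i\,\tau(\lambda\cdot\lambda)+\pi i\,\rho(K\cdot\lambda)
+\mathbf v\cdot\lambda\\
&+\sum_kp_ku_k+T(s)-T(s')\Big).
\end{split}
\end{equation}
The dot includes the intersection form. For example,
$\tau(\lambda\cdot\lambda)=\tau(h,h)-\tau(m,m)$.

An \emph{insertion} $z$ is a polynomial in the $\mu_k(H)$ and $\mu_k(E)$ with
$k\le N$, whose coefficients are functions of $\Lambda$ and of the variables
$u_k=\mu_k(\pt)$. We define $Z_\lambda[z]$ by differentiating in $s$ and $s'$ at
$p=s=s'=0$ and multiplying by the coefficients. We use the same convention for
other generating functions.

\subsection{The work of Nakajima and Yoshioka}

The torus $\mathbb T=(\C^*)^2$ acts on $X$, with weights $\ve_1,\ve_2$ on $\C^2$.
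We lift $\pt$, $H$ and $E$ to the equivariant classes of the origin, the line at
infinity and the exceptional curve. Let $M(N,n)$ be the moduli space of framed
torsion-free sheaves on $\CP$ with $c_2=n$, and let $a\in V_\C$ be the weights of
the framing. Define, by localization,
\[
\langle g\rangle=\sum_{n\ge0}(i\Lambda)^{2Nn}\int_{M(N,n)}g .
\]
There is a similar series for framed sheaves on $\hX$, with weights
$(i\Lambda)^d$. We write $\langle\kappa\rangle_m$ for the contribution to it of
the fixed points with flux $mE$.

\begin{theorem}[Nakajima and Yoshioka; Nekrasov]\label{NY}\
\begin{enumerate}
\item The coefficients of
$\mathsf F=\ve_1\ve_2\log\big\langle\exp(\sum_{k=2}^Np_k\mu_k(\pt)/\ve_1\ve_2)
\big\rangle$ are regular at $\ve_1=\ve_2=0$. Write
\[
\mathsf F=\mathsf F_0+(\ve_1+\ve_2)\mathsf H+\ve_1\ve_2\,\mathsf A
+\tfrac13(\ve_1^2+\ve_2^2)\,\mathsf B+\cdots .
\]
At $p=0$ we have $\mathsf H=0$, $\partial\mathsf F_0/\partial p_k=u_k$ and
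$\partial^2\mathsf F_0/\partial a^2=-2\pi i\,\tau^{\mathrm{inst}}$.
\item Let $j\in\Z$, and let $\kappa$ be a polynomial in the classes $\mu_k(\pt)$
and $\mu_k(E)$, where all $k\ge2$ are allowed. There is a polynomial $\Omega$ in
$\ve_1,\ve_2,\Lambda$ and $\mu_2(\pt),\dots,\mu_N(\pt)$ such that
$\sum_{m\in Q_j}\langle\kappa\rangle_m=\langle\Omega\rangle$.
\end{enumerate}
\end{theorem}

Part (1) is in \cite{NY1} and \cite[\S5]{NY2}; see also \cite{NO}. Part (2), with
all $\mu_k(\pt)$ allowed in $\Omega$, is the blow-up formula of
\cite[\S1.5]{NY3}; see also \cite[\S2]{KLT}. The classes with $k>N$ are removed
by Nekrasov's Dyson-Schwinger equation \cite{Ne}, as in \cite{JZ}. If
$\mathsf Y(x)$ is the Chern polynomial of $\cE|_0$, this equation says that
\[
\big\langle g\,\mathsf Y(x+\ve_1+\ve_2)+\Lambda^{2N}g_x/\mathsf Y(x)\big\rangle
\]
is a polynomial in $x$. Here $g$ is any polynomial in the $\mu_k(\pt)$, and $g_x$
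is its value after a box of weight $x$ is added. For $k>N$, the coefficient of
$x^{N-k}$ expresses $\langle g\mu_k(\pt)\rangle$ through monomials that have
lower degree, or the same degree and more factors. The resulting $\Omega$ is
unique, since it is determined recursively in powers of $\Lambda$.

Now consider the $\mathbb T$-fixed sheaves
$\cF=\bigoplus_i\mathcal I_i\otimes L_i$ on $X$ with flux $\lambda$, where the
$\mathcal I_i$ are ideals of finite colength. Give the $i$th summand the weight
$a_i$, and put
\[
Z_\lambda^\ve[z]=\sum_{\cF}\frac{(i\Lambda)^{d(\cF)}\;z|_{\cF}}
{e\big(\C^N-\RHom(\cF,\cF)\big)} .
\]
From now on $(\ve_1,\ve_2)=(\ve,\sqrt2\,\ve)$.

\begin{lemma}\label{limit}
We have $Z^\ve_\lambda=\varrho\,Z_\lambda+O(\ve)$, where
$\varrho=e^{4\mathsf A}\,\fD^{-2}\prod_{\alpha>0}\alpha(a)^2$. Moreover,
$\langle\kappa\rangle_m/\langle1\rangle$ tends, as $\ve\to0$, to the value on
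$\kappa$ of the $m$th term of
\begin{equation}\label{sigma}
e^{\sum p_ku_k-T(s')}\;\theta_j(v(s'))/\theta(0).
\end{equation}
\end{lemma}

\begin{proof}
As in \cite{GNY}, the series $Z^\ve_\lambda$ is a product of a factor for the
line bundles and one factor $\exp(\mathsf F/\ve_1\ve_2)$ for each fixed point of
$X$, taken at the local weights. By Riemann-Roch, the first factor at $\ve=0$ is
\[
\prod_{\alpha>0}\big(-\alpha(a)^2\big)\,
\big(\alpha(a)/\Lambda\big)^{\alpha(\lambda)^2}\;i^{K\cdot\alpha(\lambda)} .
\]
By localization, the logarithm of the rest is $\int_X\mathsf F$, with $\mathsf F$
evaluated at $a+\lambda$, at $p\,\pt+sH+s'E$ and at the Chern roots of $X$. At
$\ve=0$ this equals
\[
-\pi i\,\tau^{\mathrm{inst}}(\lambda\cdot\lambda)+\mathbf v\cdot\lambda
+\sum p_ku_k+T'(s)-T'(s')+3\mathsf H'(s)+\mathsf H'(s')
+(4-\sigma)\mathsf A+\sigma\mathsf B .
\]
Here $T'$ is the quadratic part of $\mathsf F_0$ in $p$, and $\mathsf H'$ is the
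linear part of $\mathsf H$. Dividing the result for $\hX$ by the result for $\CP$
gives the limit of $\langle\kappa\rangle_m/\langle1\rangle$. For $p=0$, the sum of
these limits over $Q$ is
$e^{\mathsf A-\mathsf B+\mathsf H'(s')-T'(s')}\theta(v(s'))$.

If $j=0$ and $\kappa$ has degree less than $2N$, then the polynomial $\Omega$ of
Theorem~\ref{NY} does not involve $\Lambda$, by homogeneity. It is therefore the
value of $\kappa$ on the trivial sheaf. Hence the sum is $1+O(s'^3)$. This gives
$e^{\mathsf B-\mathsf A}=\theta(0)$, $\mathsf H'=0$ and $T'=T$, and both claims
follow.
\end{proof}

In particular, the Taylor coefficients of (\ref{sigma}) are polynomials in $u$
and $\Lambda$.

\subsection{The Coulomb branch integral and the work of Mari\~no and Moore}

Let $\lambda_+$ and $\mathbf v_+$ be the intersections of $\lambda$ and
$\mathbf v$ with $J_t/\sqrt{J_t^2}$. Let $\lambda_-$ be the intersection of
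$\lambda$ with a class of square $-1$ orthogonal to $J_t$. For $D\in V$ put
\[
\eta=Y(2\lambda_++iD)+\mathbf v_+/2\pi\ \in V_\C^* .
\]
Use the simple roots as coordinates $a^j$ and $D^j$ on $V$, and let $\eta_j$ be
the dual coordinates. With $r=\dim V$, define
\begin{equation}\label{Psi}
\Psi=\sum_\lambda Z_\lambda\int_{D\in V}e^{2\pi i\,\eta(D)}\,
\bigwedge_{j=1}^r\frac{da^j\wedge d\eta_j}{2\pi i}\;\,dD^1\cdots dD^r .
\end{equation}
The sum runs over the fluxes for $c_1$, and $d\eta$ is taken at fixed $D$. Let
$\chi$ be a smooth function with compact support which equals $1$ near $0$. The
\emph{regularized Coulomb branch integral} is
\begin{equation}\label{Zu}
Z_{\mathrm u}=\lim_{R\to\infty}\frac1{N!}\int_{b\in V_\C}
\chi\big(|b|^2/R^2\big)\,\Psi .
\end{equation}
All such formulas are read coefficientwise in $p,s,s'$.

Up to the normalization of variables and an overall constant, $\Psi$ is the
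integrand of \cite[\S4]{MM}, with the higher contact terms of \cite{LNS}. The
variable $D$ is the auxiliary field, and the wedge product is the integral over
the fermion zero modes. By (\ref{Thomae}), $\fD^2\theta(0)^\sigma$ is their
measure $\fD^{(4-\sigma)/2}\Delta^{\sigma/8}$. For $N=2$ we recover the
integrand of \cite{MW}. The integral over $D$ is a Gaussian Thom form, of the kind
used by Kudla and Millson \cite{KM}.

Each term of $\Psi$ is a holomorphic form of top degree times the closed form
$\int e^{2\pi i\eta(D)}\bigwedge d\eta_j\,dD$. It therefore remains closed when
$\eta$ depends on further real parameters, such as $t$, and $d$ acts on these as
well.

\begin{lemma}\label{modular}
The form $\Psi$ is single-valued on the complement of the discriminant. It may be
computed in any symplectic basis of $H_1(\Sigma,\Z)$, using the transformed theta
characteristics. This remains true when $t$ varies. It also remains true when
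$\eta$ is replaced by $\eta+y$, where $y$ is a real cycle lying in the span of
the $A$-cycles of the bases in question.
\end{lemma}

\begin{proof}
Put $\mathbf x=\lambda+Y^{-1}\mathbf v/4\pi$, so that
$\eta=Y(2\mathbf x_++iD)$. Only the antiholomorphic part of $d\eta$ and its $dt$
part contribute. Completing the square replaces $2\mathbf x_++iD$ by
$\mathbf x_++iD'$, where $D'$ is Gaussian with covariance $(4\pi Y)^{-1}$. Thus
the integral over $D$ gives a factor $\det Y^{-1/2}$, and it applies the operator
$\exp(-\nabla^2/8\pi)$ to the polynomial $\bigwedge d\eta_j$ in $\mathbf x_+$.
This polynomial is at most linear in $\mathbf x_-$, because $dt\wedge dt=0$.

So the sum is a Siegel-Narain theta series with Hermite coefficients. By Poisson
summation (compare \cite[\S4]{Bo}), under
$\tau\mapsto(\mathsf a\tau+\mathsf b)(\mathsf c\tau+\mathsf d)^{-1}$ it transforms
like the series without coefficients, with $\mathbf x_+$ multiplied by
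$\mathsf c\bar\tau+\mathsf d$ and $\mathbf x_-$ by $\mathsf c\tau+\mathsf d$. The
covector $d\eta$ is then multiplied by $(\mathsf c\bar\tau+\mathsf d)^{-1}$. These
determinants cancel against those of $\det Y^{-1/2}$ and of $\fD^2da=\fD\,du$.

It follows that $\Psi$ has the automorphy factor of the quotient of two functions
(\ref{sigma}), with indices $j'$ and $j$. On $\CP$ the numerator is absent. Both
functions are single-valued, so the monodromy preserves their characteristics and
this factor is $1$. Finally, adding $y$ only changes the antiholomorphic elliptic
variable of the series from $0$ to a multiple of $y$. The transformation law
holds for all values of that variable.
\end{proof}

\subsection{Criterion for proving Theorem~\ref{MainTheorem}}

Let $\Pi$ be a partition of $\{1,\dots,N\}$ into \emph{blocks}. Let
$V_\Pi\subset V$ be the subspace where $\omega_I=0$ for all $I\in\Pi$, and write
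$\nu_\Pi$ for the orthogonal projection of $\nu$ to $V_\Pi$. We use the following
terms.
\begin{itemize}
\item A \emph{center} is a point $b^0\in V_\C$ such that $b_i^0=b_k^0$ exactly
when $i$ and $k$ lie in the same block.
\item A \emph{mode} $\fn$ is a coset of $(Q\cap V_\Pi)\otimes H^2(X,\Z)$ in the
set of all fluxes. On $\hX$ it is a pair $(\fh,\fm)$ of cosets, one for $h$ and
one for $m$.
\item A \emph{cut} is a proper nonempty subset $I$ of a block. It splits that
block as $I\sqcup I'$ and defines a finer partition $\Pi'$. We put
$a'=\omega_I(a)/|I|-\omega_{I'}(a)/|I'|$.
\item A mode on $\hX$ is \emph{primitive} if $\omega_I(\lambda_\Pi\cdot F)\ne0$
for all $\lambda\in\fn$ and all cuts $I$. Equivalently, the degree of each block
on $F$ is prime to its size. For every $\fh$ there is an $\fm$ making
$(\fh,\fm)$ primitive.
\end{itemize}

Fix a small $\xi\in V$ such that $1,\xi_1,\dots,\xi_{N-1}$ are linearly
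independent over $\Q$, and put
\[
\nu_\lambda=(\lambda\cdot J_t+\xi)_\Pi .
\]
We call $t$ a \emph{wall} for $(\Pi,\fn)$ if $\omega_I(\nu_\lambda)=0$ for some
$\lambda\in\fn$ and some cut $I$. By the choice of $\xi$, a wall is irrational and
determines $\Pi'$ and the $\Pi'$-mode $\fn'$ of $\lambda$. It is not a wall for
$(\Pi',\fn')$. We order $I$ and $I'$ so that $\omega_I(\nu_\lambda)$ increases
with $t$.

Let $\cR=\C[[u-u(b^0),\ve,\Lambda]]$. A \emph{germ} is a holomorphic function of
$(u,\Lambda)$ near $(u(b^0),0)$.

\begin{lemma}\label{Omega}
Let $\kappa$ be an insertion with coefficients in $\cR$ which does not involve
$H$.
\begin{enumerate}
\item There is a unique $\Omega_\fm(\kappa)\in\cR$ with
$\sum_{m\in\fm}\langle\kappa\rangle_m=\langle\Omega_\fm(\kappa)\rangle$.
\item If the coefficients of $\kappa$ are germs, then
$\beta_\fm(\kappa):=\Omega_\fm(\kappa)|_{\ve=0}$ is a germ. It is the value on
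$\kappa$ of the part of (\ref{sigma}) with $m\in\fm$. In particular,
$\beta_\fm(g\kappa)=g\beta_\fm(\kappa)$ for every germ $g$.
\item There are $\kappa_0$ and $n$ such that $\Lambda^{-n}\beta_\fm(\kappa_0)$ is
a unit and $g\mapsto\Lambda^{-n}\Omega_\fm(g\kappa_0)$ is a bijection of $\cR$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The equation determines $\Omega_\fm(\kappa)$ recursively in powers of
$\Lambda$. We must show that the fraction obtained at each step is a power series
in $a-b^0$ and $\ve$. Below a given order in $\Lambda$, only finitely many
$m\in Q_j$ occur. On these, the indicator function of $\fm$ is a polynomial in the
numbers $\omega_I(m)$ with $I\in\Pi$.

Choose a polynomial in $x$ which agrees to high order with $x$ at the value of
$b^0$ on $I$, and with $0$ at its other values. Sum it over the normalized Chern
roots of $\cE$ and integrate over $E$. This gives a linear combination of the
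$\mu_k(E)$. At each fixed point it equals $-\omega_I(m)$, up to terms of high
order in $(a-b^0,\ve)$. So Theorem~\ref{NY}(2) solves the equation up to an error
of arbitrarily high order. The denominators are fixed, and ideals in a power
series ring are closed. This proves (1).

(2) The formula follows from Lemma~\ref{limit}. The coefficient of each power of
$\Lambda$ has poles at most on the root hyperplanes, and by (1) it has none near
$b^0$. For small $\Lambda$, the series converges uniformly on any given compact
set disjoint from these hyperplanes. By the maximum principle on parallel lines,
it converges near $b^0$.

(3) The lowest power $\Lambda^n$ comes from the shortest vectors $m\in\fm$. Their
entries in each block differ by at most $1$, so they are the fixed points of a
product $\mathrm{Gr}$ of Grassmannians. Up to a constant, their denominators are
the tangent weights of $\mathrm{Gr}$ times factors from pairs of distinct blocks.
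The latter factors have a common nonzero value at $(a,\ve)=(b^0,0)$.

The number $\sum m_ib_i^0$ is constant on $\fm$. On $\mathrm{Gr}$, the class
$\mu_2(E)+\sum m_ib^0_i$ is the Pl\"ucker class up to sign. Let $\kappa_0$ be its
power with exponent $\dim\mathrm{Gr}$. Modulo $(\ve,\Lambda)$, the map in (3) is
then multiplication by a function whose value at $b^0$ is a nonzero multiple of
$\deg\mathrm{Gr}$.
\end{proof}

\begin{theorem}\label{Criterion}
Suppose that we are given Laurent series $\Phi_\Pi(\fn,t;z)$ and
$U_\Pi(\fn,t;z)$ in $\Lambda$, for both surfaces, all $\Pi$ and $\fn$, all $t$
that are not walls, and all insertions $z$ whose coefficients are germs. Suppose
that they are holomorphic in the center and linear in $z$ over $\C[\Lambda]$.
Suppose also that $\Phi_\Pi$ takes values in $\C((\ve))((\Lambda))$, and that it
extends continuously and $\C[[\ve]]$-linearly to coefficients in $\cR$. Assume the
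following, where $S$ denotes either $\Phi$ or $U$.
\begin{enumerate}
\item[(I)] If $V_\Pi=0$ and $\fn=\{\lambda\}$, then $\Phi_\Pi=Z^\ve_\lambda[z]$
and $U_\Pi=Z_\lambda[z]$, evaluated at $a=b^0$.
\item[(W)] On $\hX$ we have, coefficientwise,
\[
S_\Pi(\fn,t_0;z)-S_\Pi(\fn,t_1;z)=\sum_{\text{\rm walls }t_0<t<t_1}
\frac1{2\pi i}\oint S_{\Pi'}(\fn',t;z)\,da' .
\]
The integral runs over a small circle of centers of $\Pi'$ in
$b^0+V_{\Pi,\C}$. For $\Phi$, each coefficient receives only finitely many terms.
\item[(V)] If $V_\Pi\ne0$ and $\fn$ is primitive, then each coefficient of
$\Phi_\Pi$ vanishes for large $t$, and each coefficient of $U_\Pi$ tends to $0$ as
$t\to\infty$.
\item[(B)] If $\kappa$ does not involve $H$, and $z$ is a polynomial in the
$\mu_k(H)$, then
\begin{align*}
\Phi_\Pi((\fh,\fm),0;\kappa z)&=\Phi_\Pi(\fh,0;\Omega_\fm(\kappa)z),\\
U_\Pi((\fh,\fm),0;\kappa z)&=U_\Pi(\fh,0;\beta_\fm(\kappa)z).
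\end{align*}
The left sides refer to $\hX$ and the right sides to $\CP$.
\end{enumerate}
Then $\varrho=1$, and $\Phi_\Pi=U_\Pi+O(\ve)$ in all cases.
\end{theorem}

\begin{proof}
\emph{Step 1: $\Phi_\Pi$ has no pole at $\ve=0$.} We use induction on
$\dim V_\Pi$, starting from Lemma~\ref{limit}. For primitive modes the claim
follows from (W) and (V), and by continuity it holds for coefficients in $\cR$.
For $\CP$, choose $\fm$ so that $(\fh,\fm)$ is primitive, and use (B) and
Lemma~\ref{Omega}(3). Then (B) gives the claim for every mode on $\hX$ at $t=0$,
and (W) gives it for every $t$.

\emph{Step 2: $\varrho=1$.} Otherwise, the first nonzero coefficient of
$\varrho-1$ is a symmetric rational function of negative degree, with poles only
on the root hyperplanes. So it has a pole of some order $2l>0$ along
$a'=a_1-a_2=0$. Let $\{1,2\}$ be the only block of $\Pi$ with more than one
element, and let $b^0$ be general. Take a mode on $\hX$ with $h_1-h_2$ odd and
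$m_1-m_2$ even. This mode is primitive.

The function $(b_1-b_2)^2$ is a germ. Write its differential as $\sum g_kdu_k$,
and put
\[
L=\sum g_k\mu_k(E),\qquad
z=(b_1-b_2)^{2l-2}\Big(L^2-\frac{\beta_\fm(L^2)}{\beta_\fm(1)}\Big).
\]
To leading order in $\Lambda$, the insertion $L$ acts as a nonzero multiple of
$(m_1-m_2)a'$. The shortest vector of $\fm$ has $m_1=m_2$, so the fraction is a
germ divisible by $\Lambda$.

Since $\beta_\fm(z)=0$, condition (B) and Step 1 show that $U_\Pi$ and
$\Phi_\Pi|_{\ve=0}$ both vanish on $z$ at $t=0$. By (W), (V) and (I), the residues
of $(\varrho-1)Z_\lambda[z]$ over all walls then sum to zero. The lowest power of
$\Lambda$ in this sum comes from $\lambda_1-\lambda_2=\pm(H-2E)$, and these two
terms contribute equally by symmetry. Each is the residue of a unit times
\[
(a')^{-2l}\cdot(a')^{2l-2}\cdot(a')^2\cdot(a')^{2-3}=1/a' .
\]
This is a contradiction.

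\emph{Step 3.} By Step 2, the theorem holds when $V_\Pi=0$. We now repeat the
induction of Step 1 for $\Phi_\Pi|_{\ve=0}-U_\Pi$. By (W) this difference is
independent of $t$, and by (V) it vanishes for primitive modes. Applying (B) with
$\kappa=g\Lambda^n\kappa_0/\beta_\fm(\kappa_0)$, for any germ $g$, shows that it
vanishes on $\CP$. By (B) again, it vanishes for every mode on $\hX$.
\end{proof}

\section{The proof of Theorem~\ref{MainTheorem}}\label{Section4}

We construct $\Phi_\Pi$ from equivariant sheaves and $U_\Pi$ from theta forms.
For the partition with one block, we then identify them with
$N!\,Z_{\mathrm{DW}}$ and $N!\,Z_{\mathrm u}$.

\subsection{Residues and equivariant sheaves}

Consider meromorphic functions near a point $a^0$ of $b^0+V_{\Pi,\C}$, with poles
on the hyperplanes $\alpha(a-a^0)=0$, where $\alpha$ runs over the roots of the
blocks. For generic $\nu\in V_\Pi$ we have the Jeffrey-Kirwan residue
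$\JK_{\nu,a^0}$ \cite{JK,BV}. It is the linear functional that vanishes on
derivatives and has the following values. If $\alpha_1,\dots,\alpha_n$ are
positive roots forming a basis of $V_\Pi$, its value on
$1/\prod\alpha_j(a-a^0)$ is $1$ when $-\nu$ lies in the cone they span, and $0$
otherwise.

Suppose that $\omega_I$ changes from negative to positive between $\nu^-$ and
$\nu^+$, at a generic point $\nu$ of its kernel. Then
\begin{equation}\label{jump}
\JK_{\nu^-}-\JK_{\nu^+}=\Res_{a'}\circ\JK_\nu ,
\end{equation}
where the last functional is that of $\Pi'$. Indeed, both sides vanish on
derivatives, and they agree on the fractions above.

A $\mathbb T$-equivariant structure on $\cF=\bigoplus\mathcal I_i\otimes L_i$, up
to twisting each block by a character, corresponds to a point
\[
a^0\in b^0+\big((\Z\ve_1+\Z\ve_2)^N\big)_\Pi .
\]
Each block then has a Klyachko filtration \cite{Kl} along each toric curve. The
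\emph{type} of $(\lambda,a^0)$ records, for each block, the jumps of these
filtrations on the three toric curves other than $E$, with multiplicities and up
to twist. A type bounds $h$, so it contains finitely many $\cF$ with given
discriminant. Define
\begin{equation}\label{Phi}
\Phi_\Pi(\fn,t;z)=\sum_{\text{types}}\ \Big(
\sum_{\substack{(\lambda,a^0)\text{ of this type}\\ \lambda\in\fn}}
\JK_{\nu_\lambda,a^0}Z^\ve_\lambda[z]\Big).
\end{equation}
We call the inner sum the \emph{contribution} of the type. A \emph{fine type} also
records the jumps on $E$ and the discriminants of the blocks.

\begin{lemma}\label{types}\
\begin{enumerate}
\item In a fine type with nonzero contribution, the discriminants of the blocks
are bounded below by a constant depending only on $N$ and $\xi$.
\item Let $V_\Pi\ne0$ and let $\fn$ be primitive. For each $d$ there is a bound on
$t$ beyond which no type contributes to $\Lambda^d$.
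\item Under the hypotheses of Theorem~\ref{MainTheorem}, let $\Pi$ have one block,
let $J_t$ be proportional to $J$, and let $\xi$ be sufficiently small. Then
$\Phi_\Pi=N!\,Z_{\mathrm{DW}}+O(\ve)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a fine type and a block of size $k$. Consider the equivariant torsion-free
sheaves $\cF$ of this fine type, framed at the identity of the open orbit. They
form a union of $\mathbb T$-fixed components of the Quot scheme of subsheaves
$\cF\subset\cO(\Gamma)^{k}$, where $\Gamma$ is a toric divisor with large
coefficients. The quotients $\mathcal Q$ are torsion, so
$\operatorname{Ext}^2(\cF,\mathcal Q)=0$ by Serre duality. Hence the Quot scheme
and its fixed locus have virtual classes \cite{GP}. The virtual tangent space of
the fixed locus is
\[
\RHom(\cF,\mathcal Q)^{\mathbb T}=\mathfrak{gl}_k-\RHom(\cF,\cF)^{\mathbb T}.
\]

Let $\mathcal Y$ be the product of these projective schemes over the blocks. The
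group $G=\prod\mathrm{PGL}_k$ acts on it. The filtrations give an equivariant map
from $\mathcal Y$ to a product $\mathrm{Fl}$ of flag varieties. We polarize
$\mathrm{Fl}$ by weighting the jumps on each curve by the $J_t$-degree of that
curve. When $t=0$ we omit the factors for $E$.

Divide $z$ by the Euler class of the part of $-\RHom(\cF,\cF)$ with nonzero weight,
where $\cF$ is now the sum of the blocks. Cap with $[\mathcal Y]^{\mathrm{vir}}$,
and push forward to a class $\Theta$ on $\mathrm{Fl}$. The fixed points of the
maximal torus of $G$ on $\mathcal Y$ are the split sheaves, and their moments are
$(\lambda\cdot J_t)_\Pi$. By virtual localization \cite{GP} and the residue
formula \cite{JK}, the contribution of the fine type is the integral of
\[
\Theta\cdot\prod_{\text{roots }\alpha\text{ of }G}\alpha
\]
over the reduction of $\mathrm{Fl}$ by the maximal torus at the level $-\xi_\Pi$.

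In case (3) we may move this level to $0$. Slope stability of a sheaf is
equivalent to stability of its flags \cite{Ko}. By Martin's formula \cite{Ma}, the
integral is $N!$ times the integral of $\Theta$ over $\mathrm{Fl}/\!/G$. Stable
sheaves are simple, so the quotients $\mathcal Y^{\mathrm{stable}}/G$ partition
$\mathfrak M(c_2)^{\mathbb T}$. Localization on $\mathfrak M(c_2)$ gives (3).

In general, the off-diagonal part of the moment map of $G$ is a section of a
bundle with Euler class $\prod_{\alpha>0}\alpha$. So the contribution vanishes
unless some point of $\mathcal Y$ has moment exactly $-\xi_\Pi$. In each block of
such a point, the $J_t$-slope of every subsheaf exceeds that of the block by at
most $C$.

Start from the Harder-Narasimhan filtration of this block. Increase $t$ to
infinity, and refine the filtration whenever a factor stops being semistable, as
in \cite[\S4.C]{HL}. At each step, the class $c_1/\mathrm{rank}$ of a new factor
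differs from that of its parent by a class $\zeta$ with
$|\zeta\cdot J_{t'}|\le C$ for some $t'\ge t$. We have
\begin{equation}\label{zeta}
\zeta^2=2(\zeta\cdot F)(\zeta\cdot J_{t'})-(1+2t')(\zeta\cdot F)^2 ,
\end{equation}
so $\zeta^2$ is bounded above. Bogomolov's inequality for the final factors gives
(1). On $\CP$ the first filtration suffices.

If $d$ is fixed, the same inequality bounds every $\zeta^2$ below. For large $t$,
(\ref{zeta}) then forces $\zeta\cdot F=0$ at every step. Thus each block is
semistable on a general fiber, and its rank divides its degree on $F$. This is
impossible in case (2).
\end{proof}

\begin{proposition}\label{algebraic}
Modulo any power of $\Lambda$, only finitely many types contribute to
(\ref{Phi}), independently of $t$ and $z$. The series $\Phi_\Pi$ satisfy the
hypotheses of Theorem~\ref{Criterion}.
\end{proposition}

\begin{proof}
We first prove (B) and (W) for each type. At $t=0$, the vector $\nu_\lambda$ does
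not depend on $m$. The series $Z_\lambda^\ve[\kappa z]$ on $\hX$ is
$\langle\kappa\rangle_m$ times a factor independent of $m$ and $\kappa$. The series
$Z^\ve_{hH}[gz]$ on $\CP$ is $\langle g\rangle$ times the same factor. So
Lemma~\ref{Omega}(1) gives (B).

A type for $\Pi'$, together with a relative twist of $I$ and $I'$, determines a
type for $\Pi$. The relative twists index all possible poles in $a'$ near $0$. By
(\ref{jump}), the jump in the contribution of a type at a wall is the sum of the
corresponding residues of the contributions for $\Pi'$.

We now prove finiteness by induction on $\dim V_\Pi$. At a wall, the class
$\zeta=\omega_I(\lambda_\Pi)$ satisfies $|\zeta\cdot J_t|\le C$. By
Lemma~\ref{types}(1), the wall contributes only to powers $\Lambda^d$ with
$d\ge-c\,\zeta^2-C$. By (\ref{zeta}), only finitely many walls matter below a
given order. At each of them finitely many types for $\Pi'$ contribute, each with
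finitely many poles. So only finitely many types for $\Pi$ ever jump.

For primitive modes, Lemma~\ref{types}(2) now gives finiteness. It follows for
$\CP$ from (B) and Lemma~\ref{Omega}(3). It then follows for all modes on $\hX$,
at $t=0$ by (B) and for other $t$ by the statement about jumps.

Summing over types gives (B) and (W). Condition (V) is Lemma~\ref{types}(2), and
(I) holds by definition. Each coefficient is a finite combination of derivatives
of the coefficients of $z$ at points $u(b^0)+O(\ve)$. This gives continuity.
\end{proof}

\subsection{Degenerations of the Seiberg-Witten curve}

\begin{lemma}\label{charts}
Consider a holomorphic family of points $(b,\Lambda)$ on which $\Lambda\Delta$ is
not identically zero. After blowing up and taking finite branched covers, a
neighborhood of any point is covered by finitely many polydiscs in which
$\Lambda\Delta=0$ is the divisor $q_1\cdots q_n=0$. On each of them there is a
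symplectic basis with the following properties.
\begin{enumerate}
\item We have $\tau=\tau_0+\frac1{2\pi i}\sum N_j\log q_j$, where $N_j\ge0$ and
$\tau_0$ is holomorphic with $\im\tau_0\ge c$. Thus $c\le Y\le C\ell$, where
$\ell=1+\sum\big|\log|q_j|\big|$.
\item The cycles available at the given point lie in the span of the $A$-cycles.
\item The functions $v$, $\fD$, $\theta(0)$ and $T$ are holomorphic on the
polydisc.
\end{enumerate}
\end{lemma}

\begin{proof}
Resolution of singularities, the monodromy theorem and the nilpotent orbit
theorem \cite{Sch} give (1). The $A$-cycles may span any rational Lagrangian
containing the vanishing cycles. The available cycles are invariant under the
local monodromy and pairwise orthogonal, so we can arrange (2).

The entries of $\mathcal P=\partial a/\partial u$ are the $A$-periods of a basis of
differentials of the form $f(x)\,dx/\sqrt{P^2-4\Lambda^{2N}}$. Integrating over a
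fixed disc in the $x$-plane shows that their Gram matrix
$\mathcal P^*Y\mathcal P$ is bounded below. Hence
$\|\mathcal P^{-1}\|^2\le C\ell$. Since $\mathcal P^{-1}$ is single-valued, it is
holomorphic. So are $v$ and $\fD$ and, on a suitable cover, the Taylor
coefficients of $\theta(v(s))$.

Suppose that $T$ had a pole of order $l>0$ along $q_j=0$. The function
$\theta(v(s))/\theta(0)$ is $e^{T(s)}$ times a series with holomorphic
coefficients and constant term $1$. Its part of degree $2k$ in $s$ would have a
pole of order $kl$ for every $k$. But these orders are bounded by the order of
vanishing of $\theta(0)$.
\end{proof}

We call these polydiscs \emph{charts}. A form is \emph{tame} if, in each chart, it
is a holomorphic form of top degree times a form whose coefficients are
$O(\ell^C)$ with respect to the $d\bar q_j/\bar q_j$ and smooth forms. Tame forms
are locally integrable. Stokes' theorem for them has no contribution from the
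divisor, because the integral over $|q_j|=\epsilon$ is
$O(\epsilon|\log\epsilon|^C)$.

Now fix a center $b^0$ for $\Pi$ and a small $r_0>0$. Let $|b-b^0|<\delta$ and
$|\Lambda|<\delta$, with $\delta$ small. The part of $\Sigma$ where
$|\Lambda|^{2N}/r_0\le|w|\le r_0$ has one component $\Sigma_I$ for each block $I$,
and $w$ has degree $|I|$ on it. Let $\mathcal H\subset H_1(\Sigma,\Q)$ be spanned by
the classes in the groups $H_1(\Sigma_I,\Q)$ on which $w$ has winding number
zero. This is a symplectic subspace, and it is preserved by the monodromy in this
region.

For $\gamma\in H_1(\Sigma,\Q)$, let $\|\gamma\|$ be the maximum of
$|\oint_\gamma\psi|$ over holomorphic differentials $\psi$ of $L^2$-norm at most
$1$ whose periods over the $A_I$, $I\in\Pi$, vanish.

\begin{lemma}\label{split}
Fix $\gamma\in\mathcal H^\perp$. Then $\|\gamma\|\le C\delta$. Fix also a bound on
denominators. If $\delta$ is small enough, then in each chart over $(b^0,0)$ we
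have
\[
\|\gamma+\gamma'\|^2\ge c\,|\gamma'|^2/\ell
\]
for all nonzero $\gamma'\in\mathcal H$ with such denominators. Here $|\gamma'|$ is
the Euclidean norm in the basis of the chart, with $0\le\arg q_j\le2\pi$.
\end{lemma}

\begin{proof}
Let $\psi$ be as above. On each sheet, $\psi$ is holomorphic outside discs of
radius $O(\delta)$ about the values of $b^0$, and it has no periods around them.
Its Laurent expansions show that $\psi=O(\delta)$ outside the $\Sigma_I$ and on
their boundaries.

Since $\gamma\perp\mathcal H$, its part in $\Sigma_I$ is homologous, relative to
the boundary, to a multiple of the inverse image under $w$ of an arc across the
annulus. The trace of $\psi$ under $w$ is the differential of a holomorphic
function on the annulus. This function has the same mean on both boundary
circles, and its oscillation on each is $O(\delta)$. Hence
$\oint_\gamma\psi=O(\delta)$.

In a chart, take the basis of such differentials dual to the $A$-cycles in
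$\mathcal H$. The periods of $\gamma$ are single-valued and $O(\delta\sqrt\ell)$.
So they are holomorphic and vanish over $(b^0,0)$, and they are uniformly small
for small $\delta$. The periods of $\gamma'$ are $\tau f+k$, where $\tau$ is
restricted to $\mathcal H$, and $f,k$ are rational vectors with bounded
denominators. If $f\ne0$, the imaginary part of the sum has norm at least $c|f|$.
If $f=0$, its real part has norm at least $c|k|/\sqrt\ell$. The real part has the
same lower bound whenever $|k|$ is large compared with $|f|$. This proves the
inequality.
\end{proof}

\subsection{Coulomb branch integrals for Levi subgroups}

Let $0<|\Lambda|\ll\delta$. For $I\in\Pi$, the period $\omega_I(a)$ is holomorphic
on the whole ball $|b-b^0|<\delta$. Let $B$ be the submanifold of this ball on
which $\omega_I(a)=\omega_I(b^0)$ for all $I\in\Pi$.

Near each point of $\partial B$, the cycle of some cut is available. For each cut
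$I$, choose a smooth function $\varphi_I$ with values in $[0,1]$, supported where
$A_I$ is available. We require that near each point of $\partial B$ one of them
equals $1$. Put
\[
y_\lambda=\sum_{\text{cuts }I}\frac{\varphi_I}{1-\varphi_I}\,
\sgn\big(\omega_I(\nu_\lambda)\big)\,A_I .
\]
Define $\Psi_\Pi$ by (\ref{Psi}) with three changes: $\lambda$ runs over $\fn$, the
space $V$ is replaced by $V_\Pi$ with the simple roots of the blocks as
coordinates, and $\eta$ is replaced by the restriction of $\eta+y_\lambda$ to
$V_\Pi$. Set $\Psi_\Pi=0$ where some $\varphi_I=1$, and put
\[
U_\Pi(\fn,t;z)=\int_B\Psi_\Pi[z].
\]

Specifying the values of $\lambda$ on available cycles selects a Fourier
coefficient in the elliptic variable. Restricting $D$ to $V_\Pi$ amounts to
integrating over shifts of $\eta$ by the $A_I$ with $I\in\Pi$. So by
Lemma~\ref{modular}, $\Psi_\Pi$ is single-valued and may be computed in charts.

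We need one estimate, for $\Lambda$ in a compact annulus. Write $|\cdot|$ for the
norms on $V_\Pi$ and $V_\Pi^*$ defined by $Y$. For $\Lambda\ne0$, each vanishing
cycle lies over a single cluster of branch points and has winding number zero,
whereas $A_I$ has winding number $|I|$. So no nonzero combination of available
cycles is a combination of vanishing cycles. Hence $Y^{-1}$ is bounded below on
the span of the available cycles. There are finitely many patterns of signs, and
each comes from a vector $\nu_\lambda$. Therefore
$|y_\lambda|\ge c\max_I\varphi_I/(1-\varphi_I)$.

Let $\mathbf x$ be the $Y$-orthogonal projection of $\lambda$ to $V_\Pi$. The
complementary part of $\lambda$ depends only on the mode and has bounded norm.
The vector $\lambda-\lambda_\Pi$ is the $B$-part of a fixed class in
$\mathcal H^\perp\otimes H^2(X)$, so $\mathbf x-\lambda_\Pi=O(\delta)$ by
Lemma~\ref{split}. Since $y_\lambda(\nu_\lambda)\ge0$, we obtain
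\[
y_\lambda(\mathbf x_+)\ge-C\,|y_\lambda|\,(1+\delta\sqrt t).
\]
The integral over $D$ gives the Gaussian
$\exp(-2\pi|\mathbf x_++Y^{-1}y_\lambda/2|^2)$. Up to a polynomial in $\lambda$,
$y_\lambda$, $t$ and $\ell$, the $\lambda$th term of $\Psi_\Pi$ is therefore
bounded by
\begin{equation}\label{bound}
\exp\Big(-\pi|\mathbf x_+|^2-\pi|\mathbf x_-|^2-c\,|y_\lambda|^2
+C(1+\delta^2t)\Big).
\end{equation}
The coefficient of $\delta^2t$ does not depend on $\delta$ or $\Lambda$.

It follows that $\Psi_\Pi$ is tame, and that it vanishes to infinite order where
some $\varphi_I=1$. Two choices $\varphi,\varphi'$ can both be joined to
$\varphi+\varphi'-\varphi\varphi'$. By Stokes' theorem, $U_\Pi$ depends neither on
$\varphi$ nor on $\delta$.

We take all fiber integrals as distributions in $(b^0,\Lambda)$. The product of
$\Psi_\Pi$ with the holomorphic volume form in these parameters is closed and
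tame. So $U_\Pi$ is $\bar\partial$-closed. It is thus a holomorphic function of
$b^0$ and of $\Lambda$ in a punctured disc, and this disc does not depend on the
mode.

\begin{proposition}\label{analytic}
The Laurent series of the functions $U_\Pi$ satisfy the hypotheses of
Theorem~\ref{Criterion}.
\end{proposition}

\begin{proof}
Condition (I) holds by definition. At $t=0$, neither $\eta$ nor $y_\lambda$
depends on $m$ or $s'$. Summing over $m$ and using Lemma~\ref{Omega}(2) gives (B).

\smallskip
\noindent\emph{Condition} (W). Apply Stokes' theorem on $B\times[t_0,t_1]$. In a
chart, each sign in each term changes at most once. By (\ref{bound}), the terms
and their jumps are absolutely summable. So $U_\Pi(t_0)-U_\Pi(t_1)$ is a convergent
sum over walls. The term of a wall $t$ is the difference of two integrals at
$J_t$. For $\lambda\in\fn'$, the sign of the vanishing number
$\omega_I(\nu_\lambda)$ is taken to be $-1$ in the first and $+1$ in the second.

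Each of these integrals is independent of $\varphi$, so we may adapt $\varphi$ to
the wall. Outside a small ball and a thin tube about the centers of $\Pi'$, a cut
other than $I$ and $I'$ is available. We use only these other cuts there. On the
tube we use them in the transverse directions, as in the definition of
$U_{\Pi'}$. We take $\varphi_{I'}=0$, and on the tube we let $\varphi_I$ be a
function of $|a'|$ which rises from $0$ to $1$.

The two integrands now differ only in the mode $\fn'$, over an annulus in $a'$.
Introduce a real variable $y_0$ for the coefficient of $A_I$ in $y_\lambda$. The
two integrals are taken over the graphs $y_0=\mp\varphi_I/(1-\varphi_I)$. Together
these form a cylinder, which we deform to $\{|a'|=\text{const}\}\times\R$.
Integration over $y_0$ restricts $D$ to $V_{\Pi'}$, by Fourier inversion. With the
complex orientation of the annulus, the result is
$\frac1{2\pi i}\oint U_{\Pi'}(\fn',t;z)\,da'$.

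\smallskip
\noindent\emph{Condition} (V). Take $\delta$ small, and choose each $\varphi_I$
supported where the roots in $I$ are at distance at least $c\delta$ from the
others. Then take $\Lambda$ in a sufficiently small annulus. On the support of
$\varphi_I$, the cycle $A_I$ is a sum of core curves of annuli of large modulus,
so $|A_I|\le1/N$. Primitivity gives $|\omega_I(\lambda_\Pi\cdot F)|\ge1/N$, and
hence $|\lambda_\Pi\cdot F|\ge1$. It follows that
\[
|\mathbf x_+|^2+|\mathbf x_-|^2\ge\tfrac12(1+2t)\,|\mathbf x\cdot F|^2\ge t/2 .
\]
By (\ref{bound}), this region contributes $O(e^{-ct})$.

Where all $\varphi_I$ vanish, we use the charts over $(b^0,0)$. Write
$\lambda=hF+fE$, so that $\lambda\cdot J_t=h+tf$ and
$\tau(\lambda\cdot\lambda)=2\tau(h,f)-\tau(f,f)$. Apply Poisson summation in $h$,
as is done in rank two in \cite{MW,Bo}. The dual variable and $f$ combine into a
class $\gamma''\in H_1(\Sigma,\Q)$, taken modulo the $A_I$ with $I\in\Pi$. Up to a
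polynomial in $\gamma''$, $t$ and $\ell$, the resulting term is bounded by
\[
\exp\big(-c\,(1+2t)\,\|\gamma''\|^2\big).
\]

Since $F^2=0$ and $K\cdot F$ is even, the set of these classes does not depend on
the symplectic basis. They have the form $\gamma+\gamma'$, where
$\gamma\in\mathcal H^\perp$ is fixed by the mode and $\gamma'\in\mathcal H$ has
bounded denominators. In the weak coupling basis, the $B$-part of $\gamma'$ is
$\lambda_\Pi\cdot F\ne0$. So $\gamma'$ is never zero. By Lemma~\ref{split}, the
sum is $O(t^C\ell^Ce^{-ct/\ell})$. This tends to $0$, and it is bounded by a fixed
power of $\ell$. Dominated convergence gives (V).
\end{proof}

\subsection{The proof of Theorem~\ref{MainTheorem}}

Let $\Pi$ have one block, and let $J_t$ be proportional to $J$. By the coprimality
hypothesis, the numbers $\omega_I(\lambda\cdot J_t)$ lie in a discrete set that
does not contain $0$. Choose $\xi$ so small that it changes none of their signs.
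Theorem~\ref{Criterion}, Propositions~\ref{algebraic} and \ref{analytic}, and
Lemma~\ref{types}(3) give
\[
U_\Pi=N!\,Z_{\mathrm{DW}} .
\]
By homogeneity, this holds for every fixed $\Lambda\neq0$, with $B$ any
sufficiently large ball. The estimate (\ref{bound}) with $y_\lambda=0$ shows that
$\Psi$ is tame, and hence locally integrable. It remains to compare $U_\Pi$ with
(\ref{Zu}).

Choose each $\varphi_I$ to be a function of $|b|^2/R^2$ times a function of
$[b]\in\mathbb P(V_\C)$, vanishing on the support of $\chi(|b|^2/R^2)$. Then
\begin{equation}\label{shell}
U_\Pi-\int\chi\,\Psi=\int(1-\chi)\,\Psi_\Pi ,
\end{equation}
and the last integrand is supported in a shell $cR\le|b|\le CR$.

Cover the hyperplane at infinity of $\mathbb P(V_\C\oplus\C)$ by charts, and use a
partition of unity. Let $q_1,\dots,q_k$ define the divisors that lie over this
hyperplane. By homogeneity and Lemma~\ref{charts}, the $\lambda$th term of the
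integrand is
\[
\prod_{j=1}^kq_j^{\,n_j^--M}\,\bar q_j^{\,n_j^+}\cdot G_\lambda,
\qquad n_j^\pm=\tfrac12N_j(\lambda_\pm,\lambda_\pm),
\]
with respect to the forms $dq_j/q_j$ and $d\bar q_j/\bar q_j$ for $j\le k$. It is
tame in the other variables. The integer $M$ does not depend on $\lambda$. The
function $G_\lambda$ is smooth when the $q_j$ and the $\log|q_j|$ are regarded as
independent variables. Since $y_\lambda(\lambda_+)\ge0$, each of its derivatives
is $O(\ell^Ce^{-c|\lambda|^2})$, uniformly in $R$.

At a point at infinity some cycle $A_I$ is available, and its norm tends to $0$ as
$q_j\to0$ for each $j\le k$. So $A_I$ lies in the image of $N_j$. Since
$A_I(\lambda_+)\ne0$, we have $n_j^+>0$. As $t$ is rational, $n_j^+\ge c$.

Now integrate over the arguments of $q_1,\dots,q_k$. If $n_j^++n_j^->M+1$, the
factor in $q_j$ is already $O(|q_j|)$. For the other $j$, apply Taylor's theorem
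to $G_\lambda$, to an order depending only on $M$. A monomial $q_j^e\bar q_j^{e'}$
survives the integration only if $n_j^--M+e=n_j^++e'$. It then contributes
$|q_j|^{2n_j^++2e'}$. Thus the angular integral is
\[
O\big(|q_1\cdots q_k|^{c}\,\ell^Ce^{-c|\lambda|^2}\big).
\]
This bound is summable in $\lambda$ and integrable, and the shell moves to
infinity. So (\ref{shell}) tends to $0$ as $R\to\infty$. Hence the limit
(\ref{Zu}) exists and equals $U_\Pi/N!=Z_{\mathrm{DW}}$. \qed

\subsection{Examples}

Take $X=\CP$ and $c_1=H$. For $N=2$, conditions (B), (W) and (V) give
$Z_{\mathrm u}=\sum\Res_{a'=0}Z_\lambda$. The sum runs over the fluxes on $\hX$
for which $\zeta=\lambda_1-\lambda_2$ satisfies $\zeta\cdot H<0<\zeta\cdot F$. To
first order in $\mathsf q=(\Lambda/a')^4$, we have
\begin{gather*}
u_2=\tfrac14a'^2(1+8\mathsf q),\qquad \fD^2=a'^2(1-16\mathsf q),\qquad
T=-s_2^2a'^2\mathsf q,\\
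e^{-\pi i\tau(\lambda\cdot\lambda)}=(a'/\Lambda)^{\zeta^2}(1-6\zeta^2\mathsf q).
\end{gather*}
The classes $\zeta=2E-H$ and $\zeta=4E-3H$ give the first two rows of the table
below. They agree with the known invariants \cite{EG}, up to normalization and
sign conventions.

For $N=3$, the first nonempty moduli space has $c_2=2$. It is the dual plane,
which parametrizes the universal extensions
$0\to\cO^3\to\cF\to\cO_L(-1)\to0$ for lines $L$. If $H'$ is its hyperplane class,
then $\ch(\cE)=6e^{-H'}-3+e^{-H}-e^{-2H-H'}$. By Theorem~\ref{MainTheorem}, this
gives the leading term of the $\SU(3)$ integral, shown in the last row.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|c||l|}
\hline
$N$ & $d$ & coefficient of $(i\Lambda)^d$ in $Z_{\mathrm u}$\\
\hline
$2$ & $3$ & $1$\\
$2$ & $7$ & $\frac3{16}\cdot\frac{s_2^4}{4!}-\frac5{16}\cdot\frac{p_2s_2^2}{2!}
+\frac{19}{16}\cdot\frac{p_2^2}{2!}$\\
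$3$ & $10$ & $\frac19\cdot\frac{s_2^2}{2!}-\frac53\,p_2-\frac79\,s_3$\\
\hline
\end{tabular}
\end{center}

\end{document}
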